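\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\MM}{\mathcal M}
\newcommand{\BM}{\overline{\mathcal M}}
\newcommand{\BH}{\overline{\mathcal H}}
\newcommand{\BEff}{\overline{\operatorname{Eff}}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\SG}{\mathfrak S}
\newcommand{\bw}{{\bf w}}
\newcommand{\bd}{{\bf d}}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}

\title{The cone of effective divisors of $\BM_5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
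We prove that the effective cone of the moduli space of stable genus five curves is spanned by the Brill-Noether trigonal divisor and the three boundary divisors, and that every other prime divisor is big. To our knowledge, this is the first genus $g\geq 4$ in which the effective cone of $\BM_g$ is determined, or even shown to be polyhedral.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

Write $\BEff(\BM_{g,n})$ for the pseudoeffective cone of the moduli space of stable $n$-pointed curves of genus $g$. Since the work of Harris and Mumford \cite{HMu}, describing this cone has been a basic problem in the birational geometry of moduli spaces, see the survey \cite{CFM}.

Most results on its shape say that it is complicated. Chen and Coskun \cite{CC} found infinitely many extremal divisors in $\BM_{1,n}$ for $n\geq 3$. Chen and Patel \cite{CP} found further ones by pulling back Brill-Noether and Gieseker-Petri divisors, starting with the trigonal divisor in $\BM_5$. Mullane \cite{M1, M2} showed that the cone has infinitely many extremal divisors for $g\geq 2$ and $n\geq g+1$, and that it is not polyhedral for $g,n\geq 2$. Polyhedrality also fails in genus zero for large $n$ \cite{CLTU}. A recent list of such results is in \cite[Section 1]{Ch}.

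All of these constructions need marked points. The cone $\BEff(\BM_g)$ is known for $g=2$ and $g=3$ \cite{R1}. For $g\geq 4$ attention has focused on the slope, which locates one ray in the boundary of the cone. The slope is known in low genus \cite{HMo, FP}, and its order of magnitude as $g\to\infty$ was recently found in \cite{BG}. This leaves the question \emph{whether $\BEff(\BM_g)$ is polyhedral for any $g\geq 4$, and if so, what its extremal rays are}.

Genus three suggests a candidate answer, since $\BEff(\BM_3)$ is spanned by the boundary and the hyperelliptic divisor. The next genus with a Brill-Noether divisor is five, where by \cite{HMu} the closure of the locus of trigonal curves has class
\begin{equation}
\label{eqn:BN}
BN^1_3 = 8\lambda - \delta_{\irr} - 4\delta_1 - 6\delta_2.
\end{equation}
Let $D = a\lambda - b_0\delta_{\irr} - b_1\delta_1 - b_2\delta_2$ be an effective class on $\BM_5$. Then $a\geq 0$, and $D$ lies in the cone spanned by $BN^1_3$ and the boundary exactly when
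$$ b_0\leq a/8, \qquad b_1\leq a/2, \qquad b_2\leq 3a/4. $$
The first inequality is the known slope bound. The other two are \emph{upper} bounds on the separating coefficients, whereas the usual test curves bound these coefficients from below, see \cite{FP}.

Our main result is that all three inequalities hold.

\begin{theorem}
\label{thm:main}
The cone of effective divisors of $\BM_5$ is closed and simplicial. Its extremal rays are spanned by $BN^1_3$, $\delta_{\irr}$, $\delta_1$ and $\delta_2$. Every prime divisor in $\BM_5$ other than these four is big.
\end{theorem}

Theorem~\ref{thm:bounds} gives explicit bounds for the other prime divisors. In Corollary~\ref{cor:moving} we obtain the cone of moving curves of $\BM_5$, and deduce that $\BM_5$ has no rational contraction onto a variety of intermediate dimension.

The method is as follows. Everything reduces to the bound on $b_2$, which is dual to the curve class with $(\lambda,\delta_{\irr},\delta_1,\delta_2) = (3,0,0,4)$. This class has positive canonical degree, so no family of rational curves sweeping out $\BM_5$ represents it. We restrict $D$ to the trigonal divisor instead, and work on the Hurwitz space of triple covers. In genus $g$ that space has dimension $2g+1$, so $\lambda_g\theta^g$ is a curve class on it, where $\lambda_g$ is the top Hodge class and $\theta$ is the pullback of the theta divisor by a section of the Jacobian. This curve class is nonnegative on all effective divisors, and for a well chosen section it misses most of the boundary. We take such a class in genus three, attach a genus two tail, and cancel its negativity using two classes of hyperelliptic curves.

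The product $\lambda_g\theta^g/g!$ is $\lambda_g$ times a double ramification cycle \cite{Ha, GZ}, and is familiar from the double ramification hierarchy \cite{Bu}. The use of curves in the boundary to control effective divisors follows Keel and McKernan \cite{KM} and Rulla \cite{R1, R2}. Deopurkar and Patel \cite{DP} used boundary test curves on spaces of triple covers to study slopes.

Section~\ref{sec:prelim} collects the facts we need on Hodge and theta classes and on $\BM_{0,n}$. In Section~\ref{sec:theta} we define the curve classes $\lambda_g\theta^g$ on Hurwitz spaces and compute the one we use. In Section~\ref{sec:trigonal} we combine it with the hyperelliptic classes to bound $b_2$. Section~\ref{sec:cone} completes the proof of Theorem~\ref{thm:main}.

\section{Preliminaries on divisor classes}
\label{sec:prelim}

We work over the complex numbers, with rational coefficients. On $\BM_{g,n}$ we use the standard stack classes $\lambda$, $\psi_i$, $\delta_{\irr}$ and $\delta_{h;I}$, and we write $\lambda_g$ for the top Chern class of the Hodge bundle. To integrate them over a variety mapping to the coarse space, one passes to a smooth generically finite cover carrying a family of curves and divides by the degree. If $\psi=\sum\psi_i$, $\delta$ is the total boundary, and $\kappa$ is the pushforward of the square of the relative log dualizing class, then Mumford's relation reads
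\begin{equation}
\label{eqn:mumford}
\kappa = 12\lambda+\psi-\delta,
\end{equation}
see \cite[Chapter XIII]{ACG}.

The complement of $\Delta_{\irr}$ parameterizes curves of compact type. Over it the Jacobians form an abelian scheme. Let $\Theta$ be its symmetric theta class, trivialized along the zero section. A vector of integers $\bd=(d_1,\ldots,d_n)$ with sum zero defines a section $\sigma_{\bd}=\sum d_ix_i$, where the $x_i$ are the marked points. On a component $Y$ of a reducible curve, $\sigma_{\bd}$ is computed by replacing each $x_i\notin Y$ with the node of $Y$ that leads to $x_i$. We use the following results.

\begin{enumerate}[label={\upshape(\alph*)}]
\item The Hodge bundle is nef, by \cite{Fu}; see \cite[Section 4.2]{LX} for families contained in the boundary. The class $\lambda_g$ vanishes on $\Delta_{\irr}$, because the residue at a non-separating node gives a trivial quotient of the Hodge bundle.

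\item By Hain's formula \cite{Ha, GZ}, $\sigma_{\bd}^*\Theta$ is the restriction to compact type of
\begin{equation}
\label{eqn:hain}
\theta_{\bd} = \frac12\sum_i d_i^2\psi_i - \frac12\sum \Big(\sum_{i\in I} d_i\Big)^2\delta_{h;I},
\end{equation}
where each separating boundary divisor occurs once in the second sum.

\item On a principally polarized abelian scheme of relative dimension $g$ we have $\Theta^{g+1}=0$ \cite{DM}. Together with (a), this gives
\begin{equation}
\label{eqn:vanishing}
\lambda_g\,\theta_{\bd}^{g+1}=0.
\end{equation}
\end{enumerate}

\begin{lemma}
\label{lem:positive}
Let $V$ be an irreducible projective variety of dimension $2g$ with a morphism to $\BM_{g,n}$. Then $\int_V\lambda_g\theta_{\bd}^g\geq 0$.
\end{lemma}

\begin{proof}
We may assume that $V$ is smooth and carries a family of curves. The integral is zero if $V$ maps into $\Delta_{\irr}$, so suppose that the compact type locus $U\subset V$ is nonempty. Since $\Theta$ is relatively ample, there is a divisor $L$ on $V$ such that $\Theta+L$ is ample on the family of Jacobians over $U$. Pull this class back by $k\sigma_{\bd}$, where $k$ is a positive integer. We find that a multiple of $k^2\theta_{\bd}+L$ is globally generated on $U$.

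After blowing up $V$ away from $U$, we can therefore write $k^2\theta_{\bd}+L = M+G$, with $M$ nef and $G$ supported outside $U$. By (a),
$$ \int_V\lambda_g\,(k^2\theta_{\bd}+L)^g = \int_V\lambda_g M^g. $$
A nef bundle has $c_g\geq 0$ on every $g$-dimensional subvariety \cite[Theorem 8.2.1]{La}, and $M^g$ is a limit of positive multiples of such subvarieties. Hence the right side is nonnegative. Divide by $k^{2g}$ and let $k\to\infty$.
\end{proof}

Suppose that $V$ as above meets the compact type locus, and let $\sigma$ be a section of the Jacobian over that locus. Put
$$ I(V,\sigma) = \frac{1}{g!}\int_V\lambda_g\,(\sigma^*\Theta)^g. $$
By (a), this number does not depend on how $\sigma^*\Theta$ is extended to $V$. It obeys three rules.

\begin{enumerate}[label={\upshape(I\arabic*)}]
\item $I(V,k\sigma)=k^{2g}I(V,\sigma)$, and $I$ is multiplied by the degree under a generically finite base change.
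\item Suppose that the Jacobian over $V'\times V''$ is the product of Jacobians of genera $g'$ and $g''$ coming from the two factors, where $\dim V'=2g'$ and $\dim V''=2g''$. Then $I(V'\times V'',(\sigma',\sigma''))=I(V',\sigma')\,I(V'',\sigma'')$.
\item If the general curve over $V$ has a component of positive genus on which $\sigma$ is torsion, then $I(V,\sigma)=0$.
\end{enumerate}

The first holds because $\Theta$ is quadratic. The other two hold because $\Theta$ is additive and $\lambda_g$ is multiplicative on products. In (I3) the class $\sigma^*\Theta$ comes from an abelian scheme of relative dimension less than $g$, so its $g$th power vanishes by (c).

We turn to genus zero. For $S\subset\{1,\ldots,b\}$ with $2\leq |S|\leq b-2$, let $E_S=E_{S^c}$ be the corresponding boundary divisor of $\BM_{0,b}$. Averaging the usual boundary expressions for $\psi_i$ gives
\begin{equation}
\label{eqn:psi}
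\psi_i=\sum_{S\not\ni i}\frac{\binom{|S|}{2}}{\binom{b-1}{2}}E_S,
\qquad
\psi=\sum_{\{S,S^c\}}\frac{|S|\,|S^c|}{b-1}E_S.
\end{equation}
On $\BM_{0,n+1}$, with markings $1,\ldots,n,*$, let $E_k$ be the sum of the $E_S$ with $S\subset\{1,\ldots,n\}$ and $|S|=k$. The following lemma is known, see \cite{KM, R2}, and we include its short proof.

\begin{lemma}
\label{lem:genus-zero}
The classes $E_2,\ldots,E_{n-1}$ form a basis of the $\SG_n$-invariant divisor classes on $\BM_{0,n+1}$. Every $\SG_n$-invariant effective divisor has nonnegative coordinates in this basis.
\end{lemma}

\begin{proof}
These classes span, since the boundary generates the Picard group. Let $Z\sim\sum x_kE_k$ be an invariant effective divisor with no boundary component. Moving the point $*$ on a general $n$-pointed line gives $nx_{n-1}\geq 0$. For $3\leq k\leq n-1$, take a general point of $E_S$ with $|S|=k$ and move the node along the component carrying $S$. This gives $kx_{k-1}-(k-2)x_k\geq 0$. Hence all $x_k\geq 0$. The case $Z=0$, applied to a linear relation and to its negative, proves independence.
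\end{proof}

\section{Pulling back the theta divisor}
\label{sec:theta}

Let $g\geq 2$ and $b=2g+4$. Denote by $\BH_g$ the normalization of the coarse space of genus $g$ admissible triple covers with $b$ ordered simple branch points \cite[Section 4]{HMu}. The branch morphism
$$ \br:\BH_g\to\BM_{0,b} $$
is finite, so $\dim\BH_g=2g+1$. It is \'etale over $\MM_{0,b}$. By Abhyankar's lemma $\BH_g$ has quotient singularities, and hence is $\bbQ$-factorial.

A general fiber of $\br$ consists of the conjugacy classes of tuples $(\tau_1,\ldots,\tau_b)$ of transpositions that generate $\SG_3$ and have product $1$. The braid group acts transitively on these classes, by Clebsch's theorem. The cube of an elementary braid fixes every tuple and interchanges two labels. It follows that $\BH_g$ is irreducible.

Over a general point of $E_S$ the target is $P'\cup P''$, where $P'$ carries the points labeled by $S$. The monodromy group on each side is $\SG_3$ or has order two. Going through the cases, we find exactly three types of covers whose source has compact type.

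\begin{itemize}
\item[$A_S$:] Here $|S|=2h+2$. The source has two components, of genera $h$ and $g-h$, totally ramified at their common point.

\item[$B_S$:] Here $|S|=2h+2$, and the monodromy is $(12)$ at all points of $S$ and $(13)$ at all points of $S^c$. The source is a chain $R''\cup X'\cup X''\cup R'$, unramified at its three nodes. The curves $X'$ and $X''$ are double covers of $P'$ and $P''$, of genera $h$ and $g-h$, while $R'$ and $R''$ map isomorphically to $P'$ and $P''$.

\item[$C_S$:] Here $|S|=2h+1$. Over $P''$ lies a connected triple cover of genus $g-h$. Over $P'$ lie a double cover of genus $h$, ramified at its node, and a copy of $P'$.
\end{itemize}

We use the same symbols for the corresponding parts of the divisor $\br^*E_S$, \emph{with the multiplicities they have in $\br^*E_S$}. Thus $A_S=A_{S^c}$ and $B_S=B_{S^c}$, whereas $C_S\neq C_{S^c}$. The remaining components of $\br^*E_S$ lie over $\Delta_{\irr}$. We write $\equiv$ for equality of classes modulo components lying over $\Delta_{\irr}$.

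The type of a cover is determined by the ramification over the node together with the degrees of the connected components over its two sides. These data are locally constant on $\br^{-1}E_S$. Hence \emph{the parts of $\br^*E_S$ of different types are disjoint}.

At a node of ramification index $m$, the smoothing parameter of the target is the $m$th power of that of the source. Such a node therefore contributes $1/m$ times $A_S$, $B_S$ or $C_S$ to the pullback of a boundary class. The same local description shows that the space of admissible covers is already normal at the covers listed above, and that $A_S$ and $B_S$ have multiplicities three and one, respectively.

Let $2r_i+s_i$ be the fiber over the $i$th branch point. Marking these points gives a morphism $\BH_g\to\BM_{g,2b}$. For $\bw=(w_1,\ldots,w_b)\in\bbZ^b$, let $\theta_{\bw}$ be the pullback of the class \eqref{eqn:hain} associated with the section
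$$ \sigma_{\bw}=\sum_{i=1}^b w_i(r_i-s_i). $$
Put $w_S=\sum_{i\in S}w_i$. On $\BH_g$, the symbols $\psi_i$ and $\psi$ always denote pullbacks from $\BM_{0,b}$. Let $A$, $B$ and $C$ be the sums of all the distinct divisors of each type.

\begin{proposition}
\label{prop:pullback}
On $\BH_g$ we have
\begin{align}
\label{eqn:lambda}
\lambda &\equiv \frac18\psi-\frac29A-\frac18C, \\
\label{eqn:theta}
2\theta_{\bw} &\equiv \frac32\sum_iw_i^2\psi_i-\sum_{\{S,S^c\}}\big(w_S^2+w_{S^c}^2+(w_S-w_{S^c})^2\big)B_S-\frac32\sum_Sw_S^2\,C_S.
\end{align}
\end{proposition}

\begin{proof}
The first formula is a special case of \cite{KKZ, GK}, and can be checked as follows. The cotangent classes at $r_i$ and $s_i$ are $\psi_i/2$ and $\psi_i$. The total boundary of $\BM_{g,2b}$ pulls back to $\frac13A+3B+\frac32C$, up to $\equiv$. The log dualizing sheaf of the source is the pullback of that of the target, so the class $\kappa$ of the source is three times that of the target. Applying \eqref{eqn:mumford} to both curves gives
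$$ 12\lambda+\frac32\psi-\Big(\frac13A+3B+\frac32C\Big)\equiv 3(\psi-A-B-C), $$
which is \eqref{eqn:lambda}.

For the second formula, compute the degree of $\sigma_{\bw}$ on one side of each node. Up to sign, it is $0$ at the node of $A_S$. It is $w_S$, $w_{S^c}$ and $w_S-w_{S^c}$ at the three nodes of $B_S$, and $w_S$ at both nodes of $C_S$. Now apply \eqref{eqn:hain}.
\end{proof}

Define a numerical curve class $\gamma_{\bw}$ on $\BH_g$ by
$$ \gamma_{\bw}\cdot Z=\frac1{g!}\int_Z\lambda_g\,\theta_{\bw}^g. $$
By Lemma~\ref{lem:positive}, it is nonnegative on every effective divisor. It vanishes on the divisors lying over $\Delta_{\irr}$, so it respects $\equiv$.

To evaluate it we need one hyperelliptic integral. A point of $\BM_{0,2h+3}$ determines a genus $h$ double cover branched at the first $2h+2$ points, together with the two points $o,\bar o$ over the last one. Put
$$ \nu_h=I(\BM_{0,2h+3},\,\bar o-o), \qquad \nu_0=1. $$

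\begin{lemma}
\label{lem:relations}
The class $\gamma_{\bw}$ has the following properties.
\begin{enumerate}[label={\upshape(\roman*)}]
\item $\gamma_{\bw}\cdot C_S=0$ for all $S$.
\item If $|S|=2h+2$, then, with the convention $0^0=1$,
$$ \gamma_{\bw}\cdot B_S=\Big(\frac{w_S}{2}-w_{S^c}\Big)^{2h}\Big(\frac{w_{S^c}}{2}-w_S\Big)^{2(g-h)}\nu_h\,\nu_{g-h}. $$
\item For every $i$,
$$ \frac32\,w_i\,(\gamma_{\bw}\cdot\psi_i)=\sum_{S\ni i}(2w_S-w_{S^c})\,(\gamma_{\bw}\cdot B_S). $$
\end{enumerate}
\end{lemma}

\begin{proof}
On $C_S$, the double cover of $P'$ has positive genus. The component of $\sigma_{\bw}$ on it is $\sum_{i\in S}w_i(r_i-o)$, where $o$ is the node. All these points are ramification points of the double cover, so this component is $2$-torsion. Thus (i) follows from (I3).

The divisor $B_S$ maps birationally onto $E_S=\BM_{0,2h+3}\times\BM_{0,2(g-h)+3}$. Put $o=X'\cap X''$ and $\bar o=X'\cap R''$. The component of $\sigma_{\bw}$ on $X'$ is
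$$ \sum_{i\in S}w_ir_i+(w_{S^c}-w_S)\,o-w_{S^c}\,\bar o. $$
Since $2r_i\sim o+\bar o$, twice this divisor is equivalent to $(w_S-2w_{S^c})(\bar o-o)$. The computation on $X''$ is symmetric, and (ii) follows from (I1) and (I2).

By \eqref{eqn:vanishing}, the polynomial $\bw\mapsto\int_{\BH_g}\lambda_g\theta_{\bw}^{g+1}$ is identically zero. Differentiating in $w_i$ gives $\gamma_{\bw}\cdot\partial\theta_{\bw}/\partial w_i=0$. By \eqref{eqn:theta} and (i), this is (iii).
\end{proof}

\begin{lemma}
\label{lem:nu}
We have $\nu_1=\nu_2=\nu_3=1$. Moreover,
$$ I(\BM_{1,2},\,x_1-x_2)=\frac1{4!}, \qquad I(\BM_{2,1},\,K-2x_1)=\frac1{6!}. $$
\end{lemma}

\begin{proof}
By \eqref{eqn:hain}, $I(\BM_{1,2},x_1-x_2)=\int_{\BM_{1,2}}\lambda\psi_1=1/24$. The map $\BM_{0,5}\to\BM_{1,2}$ has degree $4!$, so $\nu_1=1$.

Next apply Lemma~\ref{lem:relations} with $\bw=(1,0,\ldots,0)$ and $i=2$. Sort the partitions by the size $2h+2$ of the part containing $1$, and by whether this part contains $2$. We obtain
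$$ \sum_{h=0}^g4^{-h}\left(2\binom{2g+2}{2h}-\binom{2g+2}{2h+1}\right)\nu_h\,\nu_{g-h}=0. $$
For $g=2$ this reads $\frac52(\nu_1^2-\nu_2)=0$, and for $g=3$ it reads $\frac{21}4(\nu_1\nu_2-\nu_3)=0$. Finally, $\BM_{0,7}\to\BM_{2,1}$ has degree $6!$, and $K-2o\sim\bar o-o$ in genus two.
\end{proof}

We now specialize to $g=3$ and $b=10$, and set
$$ \bw=(3,1,1,1,1,1,1,1,1,1), \qquad \Gamma=3^{-6}\gamma_{\bw}. $$

\begin{proposition}
\label{prop:Gamma}
The class $\Gamma$ is nonnegative on every effective divisor of $\BH_3$. It vanishes on all $C_S$ and on all divisors over $\Delta_{\irr}$, and
$$ \Gamma\cdot\lambda=64, \qquad \Gamma\cdot\psi_1=256. $$
Summing over the subsets $S\ni 1$ of a given size, we have:
$$
\begin{array}{c|cccc}
|S| & 2 & 4 & 6 & 8 \\ \hline
\sum\Gamma\cdot A_S & 48 & 252 & 0 & 2796 \\
\sum\Gamma\cdot B_S & 0 & 84 & 0 & 36
\end{array}
$$
\end{proposition}

\begin{proof}
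Only the numbers remain to be verified. For $1\in S$ and $|S|=2,4,6,8$, the pair $(w_S,w_{S^c})$ equals $(4,8)$, $(6,6)$, $(8,4)$, $(10,2)$. By Lemmas~\ref{lem:relations} and \ref{lem:nu}, $\Gamma\cdot B_S$ equals $0,1,0,1$, respectively. There are $\binom93=84$ such subsets of size four and $\binom97=36$ of size eight, which gives the second row.

Lemma~\ref{lem:relations} (iii), for $i=1$ and for $i\neq 1$, now yields
$$ \frac92\,\Gamma\cdot\psi_1=84\cdot6+36\cdot18, \qquad \frac32\,\Gamma\cdot\psi_i=84\cdot6+28\cdot18-8\cdot6. $$
Hence $\Gamma\cdot\psi_1=256$, $\Gamma\cdot\psi_i=640$ for $i\neq 1$, and $\Gamma\cdot\psi=6016$.

Consider $A_S$ with $|S|=4$, where $S$ need not contain $1$. Its general source is a genus one curve $X'$ and a genus two curve $X''$ meeting at a point $o$. On either component $r_i-s_i\sim3(r_i-o)$. By Riemann-Hurwitz,
$$ \sum_{i\in S}(r_i-o)\sim0 \ \text{ on } X', \qquad \sum_{i\in S^c}(r_i-o)\sim K-2o \ \text{ on } X''. $$
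If $1\notin S$, then $\sigma_{\bw}$ is trivial on $X'$, and $\Gamma\cdot A_S=0$ by (I3). This is the third entry of the first row.

If $1\in S$, the two components of $\sigma_{\bw}$ are $6(r_1-o)$ and $3(K-2o)$. The cover is determined by $(X';r_1,o)$ and $(X'';o)$. Indeed, on $X'$ it is given by the pencil spanned by $3o$ and the equivalent divisor $2r_1+s_1$, and on $X''$ it is given by $|3o|$. Thus the support of $A_S$ maps generically finitely to $\BM_{1,2}\times\BM_{2,1}$. Both have dimension six, and the degree is the number $3!\cdot6!$ of orderings of the other branch points. Since $A_S$ has multiplicity three, (I1), (I2) and Lemma~\ref{lem:nu} give
$$ \gamma_{\bw}\cdot A_S=3\cdot3!\cdot6!\cdot\frac{6^2}{4!}\cdot\frac{3^4}{6!}=3^7. $$
So $\Gamma\cdot A_S=3$, and the second entry is $84\cdot3=252$.

Let $x$ and $y$ be the first and last entries of the first row. Intersecting $\Gamma$ with the two formulas in \eqref{eqn:psi}, we get
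\begin{align*}
36\cdot256 &= 28x+15(252+84)+(y+36), \\
9\cdot6016 &= 16(x+y+36)+24(252+84).
\end{align*}
The solution is $x=48$, $y=2796$. Finally, \eqref{eqn:lambda} gives
$$ \Gamma\cdot\lambda=\frac{6016}8-\frac29(48+252+2796)=64. $$
\end{proof}

\begin{remark}
\label{rem:quartic}
The weights have a geometric origin. A general cover in $\BH_3$ is the projection of a plane quartic from one of its points $q$, and the tangent line at $r_1$ cuts out $2r_1+s_1+q$. One finds that $\sigma_{\bw}\sim3(q-s_1)$. So, up to a multiple, the section is the difference of the two residual points of a tangent line.
\end{remark}

\section{Sweeping out the trigonal divisor}
\label{sec:trigonal}

Now take $g=5$ and $b=14$. Forgetting the cover gives an $\SG_{14}$-invariant morphism
$$ \varphi:\BH_5\to\BM_5 $$
with image $BN^1_3$. Let $A_k$, $B_k$ and $C_k$ be the sums of the $A_S$, $B_S$ and $C_S$ with $|S|=k$. Counting nodes as in Section~\ref{sec:theta}, we have $\varphi^*\delta_{\irr}\equiv0$ and
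\begin{equation}
\label{eqn:delta}
\varphi^*\delta_1\equiv\frac13A_4+B_4+\frac12(C_3+C_9),
\qquad
\varphi^*\delta_2\equiv\frac13A_6+B_6+\frac12(C_5+C_7).
\end{equation}

We construct three curve classes $F_1$, $F_2$, $F_3$, viewed as linear functionals on the $\SG_{14}$-invariant divisor classes of $\BH_5$. They come from the divisors $C_5$, $B_2$, $B_6$, respectively. Each is defined by a gluing map that we describe at the general point of its source. This suffices: the source is normal, the induced map to $\BM_{0,14}$ is a standard gluing morphism, and $\br$ is finite, so the map extends to a morphism.

For the first class, fix a general genus two double cover of $\bbP^1$, and label five of its six branch points by a set $S_0$. Given a cover in $\BH_3$, glue its first branch point to the unlabeled one. Upstairs, attach the genus two curve at $r_1$ and a copy of $\bbP^1$ at $s_1$. This defines
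$$ j:\BH_3\to\BH_5. $$
As the genus two cover varies, the images of $j$ sweep out $C_{S_0}$. In particular, $C_{S_0}$ has irreducible support. Put
$$ F_1\cdot Z=\Gamma\cdot j^*Z. $$

For the other two classes, let $n=12$ or $n=8$, and choose $S$ with $|S^c|=n$. In a cover of type $B_S$, fix a general pointed curve $P'$ and let $P''$ vary. This defines
$$ j_n:\BM_{0,n+1}\to\BH_5, $$
and the images sweep out $B_S$. If $Z$ is $\SG_{14}$-invariant, then $j_n^*Z$ is $\SG_n$-invariant. Write $[j_n^*Z]_5$ for its coefficient of $E_5$ in the basis of Lemma~\ref{lem:genus-zero}, and put
$$ F_2\cdot Z=66\,[j_{12}^*Z]_5, \qquad F_3\cdot Z=28\,[j_8^*Z]_5. $$

\begin{lemma}
\label{lem:intersection}
The classes $F_1$, $F_2$, $F_3$ have the following intersection numbers:
$$
\begin{array}{c|ccc|cccc}
 & C_5 & B_2 & B_6 & \varphi^*\lambda & \varphi^*\delta_{\irr} & \varphi^*\delta_1 & \varphi^*\delta_2 \\ \hline
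F_1 & -256 & 36 & 84 & 64 & 0 & 0 & 56 \\
F_2 & 66 & -10 & 0 & 18 & 0 & 0 & 33 \\
F_3 & 28 & 0 & -10 & 4 & 0 & 0 & 4
\end{array}
$$
\end{lemma}

\begin{proof}
Since the parts of $\br^*E_S$ of different types are disjoint, the pullbacks of $A_S$, $B_S$ and $C_S$ can be read off from the gluing maps in genus zero.

The normal bundle of $E_{S_0}$ gives $j^*C_{S_0}=-\psi_1$. Any other boundary divisor of $\BM_{0,14}$ meeting the image of $\br\circ j$ has $S_0$ on one side. It restricts to the boundary divisor of $\BM_{0,10}$ obtained by replacing $S_0$ with the label $1$. Replacing a transposition by five copies of itself changes neither the monodromy groups of the two sides nor the monodromy around the node. Hence the type of the cover is preserved.

Proposition~\ref{prop:Gamma} therefore shows that $F_1$ respects $\equiv$, that it vanishes on $A_4$, $B_4$ and all $C_k$ with $k\neq5$, and that
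$$ F_1\cdot C_5=-256, \quad F_1\cdot B_2=36, \quad F_1\cdot B_6=0+84, \quad F_1\cdot A_6=48+252. $$
By \eqref{eqn:delta}, $F_1\cdot\varphi^*\delta_1=0$ and $F_1\cdot\varphi^*\delta_2=100+84-128=56$. The attached curve is constant, so $F_1\cdot\varphi^*\lambda=\Gamma\cdot\lambda=64$.

Similarly $j_n^*B_S=-\psi_*$, and by \eqref{eqn:psi} the coefficient of $E_5$ in $\psi_*$ is $10/\binom n2$. Consider a boundary divisor $E_T$ of $\BM_{0,n+1}$, where $T\subsetneq S^c$. The monodromy is $(13)$ at all points of $T$, while the remaining points generate $\SG_3$. If $|T|$ is odd, the cover has type $C_T$, and $j_n^*C_T=E_T$. If $|T|$ is even, its source is not of compact type.

It follows that $F_2$ and $F_3$ respect $\equiv$, and that their only nonzero values on the $A_k$, $B_k$ and $C_k$ are those displayed. Their values on $\varphi^*\delta_1$ and $\varphi^*\delta_2$ follow from \eqref{eqn:delta}. By \eqref{eqn:psi},
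$$ F_2\cdot\psi=\frac{45\cdot66-24\cdot10}{13}=210, \qquad F_3\cdot\psi=\frac{45\cdot28-48\cdot10}{13}=60. $$
Then \eqref{eqn:lambda} gives $F_2\cdot\varphi^*\lambda=(210-66)/8=18$ and $F_3\cdot\varphi^*\lambda=(60-28)/8=4$.
\end{proof}

Each $F_i$ is negative on the divisor it comes from. However, the three negative entries can be cancelled at the same time. Put
$$ F=35F_1+126F_2+23F_3. $$
By Lemma~\ref{lem:intersection},
\begin{equation}
\label{eqn:F-boundary}
F\cdot C_5=0, \qquad F\cdot B_2=0, \qquad F\cdot B_6=2710,
\end{equation}
\begin{equation}
\label{eqn:F-moduli}
F\cdot\varphi^*\lambda=4600, \qquad F\cdot\varphi^*\delta_{\irr}=F\cdot\varphi^*\delta_1=0, \qquad F\cdot\varphi^*\delta_2=6210.
\end{equation}

\begin{theorem}
\label{thm:b2}
Let $D$ be an effective divisor on $\BM_5$ of class $a\lambda-b_0\delta_{\irr}-b_1\delta_1-b_2\delta_2$ whose support does not contain $BN^1_3$. Then
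$$ b_2\leq\frac{20}{27}\,a. $$
\end{theorem}

\begin{proof}
Since $\BH_5$ is irreducible, $\varphi^*D$ is an $\SG_{14}$-invariant effective $\bbQ$-divisor. The group $\SG_{14}$ acts transitively on the components of each of $C_5$, $B_2$ and $B_6$. We can therefore write
$$ \varphi^*D=m_1C_5+m_2B_2+m_3B_6+Z, $$
where $m_i\geq0$ and $Z$ is an invariant effective $\bbQ$-divisor containing none of those components.

The images of $j$, $j_{12}$ and $j_8$ sweep out components of these three divisors. For general choices of the fixed data, the pullbacks of $Z$ by all three maps are thus effective. Proposition~\ref{prop:Gamma} gives $F_1\cdot Z\geq0$, and Lemma~\ref{lem:genus-zero} gives $F_2\cdot Z\geq0$ and $F_3\cdot Z\geq0$. By \eqref{eqn:F-boundary} we conclude that $F\cdot\varphi^*D\geq0$. By \eqref{eqn:F-moduli} this says
$$ 4600\,a-6210\,b_2=230\,(20a-27b_2)\geq0. $$
\end{proof}

\section{Determining the effective cone}
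\label{sec:cone}

It remains to bound $b_0$ and $b_1$. We do so by the standard restriction to genus two tails, as in \cite{EH, FP}.

The rational Picard group of $\BM_{2,1}$ has a basis consisting of $\delta_{\irr}$, $\delta_1$ and the Weierstrass divisor $W$. We have $10\lambda=\delta_{\irr}+2\delta_1$ and $W=3\psi-\lambda-\delta_1$, see \cite{EH}. These three divisors span the effective cone of $\BM_{2,1}$ \cite{R1}. This also follows from Lemma~\ref{lem:genus-zero}, because the birational morphism $\BM_{0,7}/\SG_6\to\BM_{2,1}$ contracts $E_4$ and maps $E_2$, $E_3$, $E_5$ onto $\Delta_{\irr}$, $\Delta_1$, $W$.

\begin{lemma}
\label{lem:tails}
Let $D$ be an effective divisor on $\BM_5$ of class $a\lambda-b_0\delta_{\irr}-b_1\delta_1-b_2\delta_2$ whose support does not contain $\Delta_2$. Then
$$ b_0\leq\frac{3a+b_2}{30}, \qquad b_1\leq\frac{a+2b_2}{5}. $$
\end{lemma}

\begin{proof}
Let $\xi:\BM_{2,1}\to\BM_5$ attach a fixed general pointed curve of genus three. Then $\xi^*D$ is effective, and $\xi^*\delta_2=-\psi$. Hence
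\begin{align*}
\xi^*D &= a\lambda+b_2\psi-b_0\delta_{\irr}-b_1\delta_1 \\
&= \frac{b_2}3W+\Big(\frac{3a+b_2}{30}-b_0\Big)\delta_{\irr}+\Big(\frac{a+2b_2}5-b_1\Big)\delta_1,
\end{align*}
and all three coefficients in the last line are nonnegative.
\end{proof}

\begin{theorem}
\label{thm:bounds}
Let $D\subset\BM_5$ be a prime divisor other than $BN^1_3$, $\Delta_{\irr}$, $\Delta_1$ and $\Delta_2$, with class $a\lambda-b_0\delta_{\irr}-b_1\delta_1-b_2\delta_2$. Then $a>0$ and
$$ \frac{b_0}a\leq\frac{101}{810}<\frac18, \qquad \frac{b_1}a\leq\frac{67}{135}<\frac12, \qquad \frac{b_2}a\leq\frac{20}{27}<\frac34. $$
\end{theorem}

\begin{proof}
The class $\lambda$ is the pullback of an ample class under the Torelli morphism to the Satake compactification. This morphism is injective on $\MM_5$ and contracts the three boundary divisors. Therefore $a\lambda^{12}=\lambda^{11}\cdot D>0$, and so $a>0$. The bound on $b_2$ is Theorem~\ref{thm:b2}. Substituting it into Lemma~\ref{lem:tails} gives the other two.
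\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eqn:BN}, the classes $BN^1_3$, $\delta_{\irr}$, $\delta_1$, $\delta_2$ form a basis of the rational Picard group of $\BM_5$. Any other prime divisor has class
$$ D=\frac a8\,BN^1_3+\Big(\frac a8-b_0\Big)\delta_{\irr}+\Big(\frac a2-b_1\Big)\delta_1+\Big(\frac{3a}4-b_2\Big)\delta_2. $$
All four coefficients are strictly positive, by Theorem~\ref{thm:bounds}. Hence the four classes span the effective cone, and $D$ lies in its interior, which means that $D$ is big.
\end{proof}

\begin{corollary}
\label{cor:moving}
The following statements hold on $\BM_5$.
\begin{enumerate}[label={\upshape(\roman*)}]
\item The closed cone of moving curves is spanned by the four classes whose intersection numbers with $(\lambda,\delta_{\irr},\delta_1,\delta_2)$ are
$$ (1,0,0,0), \quad (1,8,0,0), \quad (1,0,2,0), \quad (3,0,0,4). $$
\item Every $\bbQ$-divisor has Iitaka dimension $-\infty$, $0$ or $12$. In particular, there is no rational contraction $\BM_5\dashrightarrow Y$ with $0<\dim Y<12$.
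\end{enumerate}
\end{corollary}

\begin{proof}
By \cite{BDPP}, the closed cone of moving curves is dual to $\BEff(\BM_5)$. Up to positive scalars, the classes in (i) form the basis dual to $BN^1_3$, $\delta_{\irr}$, $\delta_1$, $\delta_2$.

If a multiple of a divisor $L$ moves in a pencil, then some member of the pencil passes through a general point of $\BM_5$. That member has a component different from the four extremal divisors, so $L$ is big by Theorem~\ref{thm:main}. For a rational contraction onto $Y$, the pullback of an ample class has Iitaka dimension $\dim Y$. This proves (ii).
\end{proof}

\begin{remark}
We do not claim that the constant $20/27$ is optimal, and our argument does not decide whether $\BEff(\BM_g)$ is polyhedral in any other genus $g\geq4$. It uses the fact that the Brill-Noether divisor in genus five has dimension exactly $2g+1$, so that it is dominated by a space of triple covers. Lemma~\ref{lem:positive} holds in all genera, and one may ask whether it also leads to the effective cones in genus $7$, $8$ and $9$.
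\end{remark}

\end{document}
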